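# Jordan cells in the continuum limit of periodic percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Transfer matrices of periodic loop models have Jordan cells at finite size. We determine the Jordan structure of the continuum limit for critical percolation, in the sector without defects. The probability that the interfaces around a hole of radius $\varepsilon$ form a given link state has a convergent expansion in powers of $\varepsilon$ and $\log\varepsilon$. Its coefficients generate a module over two copies of the Virasoro algebra. We show that this module is filtered by products of Verma modules and has three indecomposable summands, and we count the Jordan cells of $L_0$ of each rank at each conformal weight. Every rank occurs. For instance, if $3\nmid j$, the $2j$-arm exponent appears through a term $\varepsilon^{(4j^2-1)/12}(\log\varepsilon)^{\lfloor j/3\rfloor}$.

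Keywords: periodic Temperley-Lieb algebra, percolation, logarithmic conformal field theory, Jordan structure, indecomposable representations, Virasoro algebra.

## 1 Introduction

Logarithms in the correlation functions of a conformal field theory signal that the generator $L_0$ is not diagonalizable [1]. Morin-Duchesne and Saint-Aubin [2] looked for this property in periodic loop models of finite size. Within a sector with a fixed number of defects, they constructed Jordan cells of rank two and found cells of ranks three and four by computer. They asked what these structures become in the continuum limit, and described the identification of its Virasoro representations as an outstanding problem.

The physics literature offers several predictions. For generic loop weights, cells of rank two should emerge in the limit [3]. For percolation, Vasseur, Jacobsen and Saleur [4] proposed an observable with one logarithm, and Gainutdinov, Read, Saleur and Vasseur [5] conjectured, from a supersymmetric spin chain, that the ranks are unbounded.

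Less has been proved. Camia and Feng [6] established logarithmic correlations in percolation and constructed a logarithmic pair of fields. Sun, Xu and Zhuang [7] proved Cardy's crossing formulas for the annulus [8]. They also discuss the logarithms that arise from counting non-contractible loops, which amounts to differentiating with respect to the weight of these loops. At fixed loop weights, we know of no proof of a cell of rank larger than two in the scaling limit of percolation.

This paper gives the complete answer for site percolation on the triangular lattice, in the sector without defects. The main results are theorem 2.1 and corollary 2.2. The continuum limit is defined through limits of probabilities, and the Virasoro algebra acts on them by deforming the domain. The resulting module has the full character predicted for this sector [9].

The method is to move the weight $\alpha$ of non-contractible loops away from $1$. The amplitudes then split into a sum over Verma modules, with no logarithms. Individual terms have poles at $\alpha=1$, but their sum does not. The poles come from the inverse of the loop-to-spin intertwiner used in [2]. We combine their orders with the regularity of the sum to identify the limiting module with an associative algebra, in which the nilpotent part of $L_0$ is central.

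Several tools are borrowed. The auxiliary integral formula of section 3 combines Cardy's partition function [8] with screening integrals [10], which have been applied to SLE in [11, 12]. Its proof follows the diffusion approach of [13, 14]. The Casimir operator of lemma 5.2 goes back to Feigin, Fuchs and Kac [15]. Studying a block through its deformation and its centre is an idea of Soergel [16], and building a bulk module from a boundary state is in the spirit of [17].

Section 2 gives the definitions and states the results. Section 3 decomposes the amplitudes for generic $\alpha$, section 4 computes the poles, and section 5 finds the Jordan cells. The analysis behind the integral formula is in the two appendices.

## 2 Percolation on the annulus and the Virasoro algebra

### 2.1 Link states and their probabilities

A *link state* on $n=2j$ points of a circle is a pairing by non-crossing arches drawn in an annulus, up to isotopy. Each arch *covers* one of the two arcs between its ends. Link states span the representation of the periodic Temperley-Lieb algebra denoted $\omega_0$ in [2]. Contractible loops have weight $\beta=1$ throughout.

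Draw a link state $a$ outside the circle and a link state $\sigma$ inside. If they form $l$ non-contractible loops, set $\mathcal G(\alpha)_{a\sigma}=\alpha^l$. This Gram matrix is invertible for $\alpha\notin\{\pm1,\pm2\}$ [18].

A *datum* consists of:

- a Jordan domain $\Omega\ni0$ with analytic boundary;
- an even number $n\ge0$ of marked points on $\partial\Omega$;
- an alternating black and white colouring of the boundary arcs;
- a link state $\sigma$ on the marked points.

Colour the hole $\{|z|\le\varepsilon\}$ white. Colour the remaining hexagons of a fine honeycomb lattice in $\Omega$ black or white, independently with probability $\frac12$. The interfaces issued from the marked points form a link state. Let $\mathcal N$ be the number of closed interfaces around the hole, and put
$$Z_\sigma(\alpha)=\lim_{\text{mesh}\to0}\mathbb E\big[\alpha^{\mathcal N};\ \text{the link state is }\sigma\big],\qquad P_\varepsilon=Z_\sigma(1).$$
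The limits exist by section 3.

On a cylinder, one row of hexagons acts as an element of the periodic Temperley-Lieb algebra. The expectation above is then a matrix element, in $\omega_0$, of a power of this transfer matrix. In the plane, that power is replaced by the dilation by $\varepsilon$.

The boundary arcs left uncovered by a link state $a$ all have the same colour. Set $\nu_a=0$ if it is white and $\nu_a=1$ if it is black. The colour changes across each loop, so
$$\mathcal G(-\alpha)_{a\sigma}=(-1)^{\nu_a+\nu_\sigma}\mathcal G(\alpha)_{a\sigma}.\tag{2.1}$$

### 2.2 The action of the Virasoro algebra

A *field* is a function of the datum. The flow of the vector field $-tz^{m+1}$, for $t\in\mathbb C$ and $m\in\mathbb Z$, moves $\partial\Omega$ and the marked points. Write the derivative of a field along this flow as $tL_m+\bar t\bar L_m$. The $L_m$ and $\bar L_m$ are two commuting copies of the Virasoro algebra with $c=0$.

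Suppose that a field $f_\varepsilon$ depends only on the conformal type of the marked annulus $\Omega\setminus\{|z|\le\varepsilon\}$. The vector fields $tz^{m+1}-\bar t\varepsilon^{2m}z^{1-m}$ are tangent to the hole. Together with scale invariance, this gives
$$L_mf_\varepsilon=\varepsilon^{2m}\bar L_{-m}f_\varepsilon,\qquad (L_0+\bar L_0)f_\varepsilon=\varepsilon\partial_\varepsilon f_\varepsilon.\tag{2.2}$$

Let $V(h)$ be the Verma module of weight $h$ and $L(h)$ its irreducible quotient. The subspace of $L(h)$ where $L_0=\Delta$ is written $L(h)_\Delta$. Set
$$h_p=\frac{p^2-1}{24},\qquad \mathcal P=1+3\mathbb Z,\qquad d(p)=\Big\lfloor\frac{|p|+1}6\Big\rfloor.$$
We call $d(p)$ the *depth* of $p$. The set $\mathcal P$ splits into three *families*, whose first weights $h_p$ are:

| family | depth 0 | depth 1 | depth 2 |
|---|---|---|---|
| $1+6\mathbb Z$ | $0$ | $1,\ 2$ | $5,\ 7$ |
| $-2+12\mathbb Z$ | $1/8$ | $33/8$ | $65/8$ |
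| $4+12\mathbb Z$ | $5/8$ | $21/8$ | $85/8$ |

Write $k\prec p$ if $k$ and $p$ are in the same family and $d(k)<d(p)$. We use the theorem of Feigin and Fuchs [19]: for $k\in\mathcal P$, the composition factors of $V(h_k)$ are the $L(h_p)$ with $p\succeq k$, each once, and each such $V(h_p)$ embeds in $V(h_k)$.

### 2.3 The main theorem

**Theorem 2.1.** *For each datum and small $\varepsilon$ there is a convergent expansion*
$$P_\varepsilon=\sum_\Delta\varepsilon^{2\Delta}\,W_\Delta(\log\varepsilon),\qquad \Delta\in\bigcup_{p\in\mathcal P}(h_p+\mathbb Z_{\ge0}),$$
*where the $W_\Delta$ are polynomials. Let $\mathcal H$ be the module generated by their coefficients under the $L_m$ and $\bar L_m$.*

*(i) $\mathcal H$ has an increasing filtration with quotients $V(h_p)\otimes V(h_p)$, $p\in\mathcal P$, in order of increasing $|p|$. It is the direct sum of three indecomposable modules, one for each family.*

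*(ii) $L_0$ and $\bar L_0$ have the same nilpotent part. Their Jordan cells in the generalized eigenspace $(\Delta,\bar\Delta)$ are as follows. Each pair $(p,\bar p)$ in the same family contributes $\dim L(h_p)_\Delta\cdot\dim L(h_{\bar p})_{\bar\Delta}$ copies of the cells in the table. Here $d=\min(d(p),d(\bar p))$, and non-positive ranks are omitted.*

| pair $(p,\bar p)$ | ranks of the cells |
|---|---|
| even | $d+1$ |
| odd, with $p=\bar p$ or $d(p)\ne d(\bar p)$ | $d+1$ and $d-1$ |
| odd, with $p\ne\bar p$ and $d(p)=d(\bar p)$ | $d$ and $d-1$ |

**Corollary 2.2.** *The largest degree of $W_\Delta$, over all data, is $\max\{d(p):p\in\mathcal P,\ \Delta-h_p\in\mathbb Z_{\ge0}\}$.*

*Let $\Omega$ be the unit disc with marked points $e^{ix_1},\dots,e^{ix_{2j}}$, where $3\nmid j$, and let $\sigma$ consist of $j$ concentric arches. Then the coefficient of $\varepsilon^{(4j^2-1)/12}$ in $P_\varepsilon$ has degree exactly $\lfloor j/3\rfloor$ in $\log\varepsilon$. Its leading coefficient is a non-zero multiple of $\prod_{k<l}|\sin\frac{x_l-x_k}2|^{1/3}$.*

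The first logarithm is thus $\varepsilon^2\log\varepsilon$, and the first cell of rank three gives $\varepsilon^{10}\log^2\varepsilon$.

## 3 The amplitudes for generic $\alpha$

*In this section the annulus is mapped conformally onto a cylinder of circumference $2\pi$ and height $\tau$, with the marked points $x_1,\dots,x_n$ on the real line. We write $\alpha=2\cos\theta$, $\omega=e^{2\pi i/3}$, $q=e^{-2\tau}$ and $(q)_\infty=\prod_{m\ge1}(1-q^m)$.*

### 3.1 Screening integrals

Let $\eta=q^{1/24}(q)_\infty$ and
$$\vartheta(z)=2\sin\frac z2\prod_{m\ge1}\frac{(1-q^me^{iz})(1-q^me^{-iz})}{(1-q^m)^2}.$$

Fix a link state $a$ and put the origin at an uncovered point. Its arches are then intervals $A\subset(0,2\pi)$. Choose a point $w_A$, called a *screening*, in each arch.

The *spin* of $A$ is the function equal to $+1$ between the left end of $A$ and $w_A$, to $-1$ between $w_A$ and the right end, and to $0$ elsewhere. Let $\Sigma$ be the sum of all the spins and $Y=\int_0^{2\pi}\Sigma$. Let $\phi_A$ be the sum, at the point $w_A$, of the spins of the arches nested in $A$.

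List the marked points and screenings as $z_1,\dots,z_{3j}$, with charges $c_k=1$ for marked points and $c_k=-2$ for screenings. With $b_0=\Gamma(\frac13)^2/\Gamma(\frac23)$, define
$$\langle f\rangle_a=b_0^{-j}\int f(Y)\prod_{k<l}\vartheta(|z_k-z_l|)^{c_kc_l/3}\prod_A\omega^{\phi_A}\,dw_A.\tag{3.1}$$
Finally, let $D_m=\sin((m+1)\theta)/\sin\theta$ and
$$J_a=\frac{\langle U\rangle_a}\eta,\qquad U(Y)=\sqrt{\frac\pi\tau}\sum_{m\in\nu_a+2\mathbb Z}D_m\,e^{-(Y+2\pi m-\pi)^2/12\tau}.$$

Call a sequence of marked lattice annuli *admissible* if the mesh tends to zero and the annuli converge in the sense of Carathéodory, with their marked points, to an annulus with parameters $(\tau,x)$.

**Proposition 3.1.** *For $-1<\alpha<1$, the limits $Z_\sigma(\alpha)$ exist along every admissible sequence, and $\sum_\sigma\mathcal G(\alpha)_{a\sigma}Z_\sigma(\alpha)=J_a$.*

The proof is in appendix B.

By Vitali's theorem, $Z_\sigma$ is a power series in $\alpha$ with non-negative coefficients. Since $\mathcal G_{\sigma\sigma}=1$, these coefficients are bounded by those of the entire function $J_\sigma$. Hence $Z_\sigma$ is entire in $\alpha$. The variables $\mathcal N$ are tight by the RSW and BK inequalities, so the lattice probabilities converge to $Z_\sigma(1)$.

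### 3.2 The decomposition into Verma modules

Define
$$C(p)=\frac{\sqrt3}2\,\frac{\sin(\pi p/2)}{\sin(\pi p/3)},\qquad F_\sigma(p)=\frac{q^{h_p}}{(q)_\infty}\sum_a\mathcal G\big(2\cos\tfrac{\pi p}3\big)^{-1}_{\sigma a}\,\langle e^{ipY/6}\rangle_a.$$

**Lemma 3.2.** *$F_\sigma$ is even in $p$. For $\alpha\ne\pm1,\pm2$,*
$$Z_\sigma(\alpha)=\sum_{k\in\mathbb Z}(-1)^{k\nu_\sigma}C(p_k)F_\sigma(p_k),\qquad p_k=\frac{3\theta}\pi+3k.\tag{3.2}$$

*Proof.* Poisson summation gives
$$U(Y)=\frac{\sqrt3}2\sum_k(-1)^{k\nu_a}q^{p_k^2/24}\,\frac{\sin(\pi p_k/2-p_kY/6)}{\sin(\pi p_k/3)}.$$
For $-1<\alpha<1$, proposition 3.1 shows that $J_a$ is real and invariant under reflection. A reflection reverses the spins, so it conjugates the phases in (3.1) and changes $Y$ into $-Y$. Therefore $\langle U(Y)\rangle_a=\langle U(-Y)\rangle_a$.

For generic $\theta$ the exponents $p_k^2/24$ are distinct modulo $1$, so this identity holds for each $k$ separately. Thus $\langle\sin(pY/6)\rangle_a=0$ for generic $p$, and hence for all $p$. Equation (3.2) follows from (2.1) and analytic continuation in $\theta$. $\square$

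We now regard $F(p)$ as a field depending on $\varepsilon$. The conformal parameters of the annulus are obtained from the harmonic function
$$\log|z|+a_0+\operatorname{Re}\sum_{m\ge1}(a_mz^m-\bar a_m\varepsilon^{2m}z^{-m})$$
that vanishes on $\partial\Omega$. This function is given by a Neumann series in $\varepsilon^2$. So $q/\varepsilon^2$ and the $x_k$ are analytic in $\varepsilon^2$ near $0$ and in the boundary curve. It follows that
$$F(p)=\sum_{m\ge0}\varepsilon^{2h_p+2m}F^{(m)}(p).$$

The leading coefficient $\Phi(p)=F^{(0)}(p)$ is the conformal radius of $\Omega$ to the power $-2h_p$, times a rotation-invariant function of the uniformized marked points. It is therefore a primary field of weights $(h_p,h_p)$.

When $V(h_p)$ is irreducible, its Shapovalov form identifies $V(h_p)\otimes V(h_p)$ with the space $\operatorname{End}V(h_p)$ of matrices with finitely many non-zero entries. There $L_m$ acts by left multiplication, and $\bar L_m$ by right multiplication by $L_{-m}$. Let $\mathrm{id}_m$ be the projector on level $m$. Let $\pi$ be the module map from $\operatorname{End}V(h_p)$ to fields with $\pi(\mathrm{id}_0)=\Phi(p)$.

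**Lemma 3.3.** *For generic $p$, $F^{(m)}(p)=\pi(\mathrm{id}_m)$ for all $m$.*

*Proof.* First let $\Omega$ be the unit disc. Realize $V(h_p)$ as a Fock space with $c=0$ [10]. The vertex operator of charge $c_k/\sqrt3$ has weight $c_k(c_k-1)/6$, which is $0$ for marked points and $1$ for screenings.

Let $\mathcal V$ be the product of these operators, integrated as in (3.1) and multiplied by $\mathcal G^{-1}$. The trace over the oscillators turns each factor $2\sin(z/2)$ into $\vartheta(z)$ and supplies $1/(q)_\infty$. Thus $\operatorname{tr}(q^{L_0}\mathcal V)=F(p)$. In commutators the screenings give total derivatives, so $[L_m,\mathcal V]=-i\sum_ke^{imx_k}\partial_{x_k}\mathcal V$.

The maps $y\mapsto\operatorname{tr}(y\mathcal V)$ and $y\mapsto\pi(y)|_{\rm disc}$ agree on $\mathrm{id}_0$. Both turn $[L_m,\cdot\,]$ into $i\sum_ke^{imx_k}\partial_{x_k}$. For the second map, this is because $L_m-\bar L_{-m}$ moves only the marked points of the disc. By induction on the level, $\mathrm{id}_0$ generates $\operatorname{End}V(h_p)$ under these commutators. So the two maps coincide, and the lemma holds on the disc.

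For general $\Omega$, both $F(p)$ and $\sum_m\varepsilon^{2h_p+2m}\pi(\mathrm{id}_m)$ satisfy (2.2). If they differ, the first non-zero coefficient $g$ of their difference is homogeneous and is killed by all $L_m,\bar L_m$ with $m>0$.

Rescale so that $\Omega$ is the image of the disc under $f(z)=z+O(z^2)$, and transport the datum by the maps $f(rz)/r$, $0\le r\le1$. To any order in $r$, these maps are compositions of flows of the fields $z^{m+1}$, $m>0$. Hence $g$ vanishes to all orders at $r=0$. It is analytic in $r$, so it vanishes at $r=1$. $\square$

## 4 The intertwiner and the poles of the primary fields

*In this section $\Omega$ is the unit disc and $0<x_1<\dots<x_n<2\pi$, with $n=2j\ge2$. The point $0$ of the circle is called the seam. The link state $\sigma_j$ has all its arches across the seam.*

**Proposition 4.1.** *Let $p_0=2j+3r$ with $r\in\{0,1\}$. There is a constant $K\neq0$ such that*
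$$\lim_{p\to p_0}(p-p_0)^{\lceil j/3\rceil}\,\Phi_{\sigma_j}(p)=K\prod_{k<l}\Big(\sin\frac{x_l-x_k}2\Big)^{1/3}\Big(e^{-\frac i2\sum_kx_k}E_j(e^{ix_1},\dots,e^{ix_n})\Big)^r,$$
*where $E_j$ is the elementary symmetric polynomial of degree $j$.*

*Proof.* Let $R_a$ be $\langle e^{ipY/6}\rangle_a$ at $q=0$, and put $\theta=\pi p/3$. Then $R=\mathcal G(2\cos\theta)\Phi$. The phases in (3.1) are those obtained by integrating an analytic branch of the integrand along disjoint arches in the upper half-plane.

For $s\subset\{1,\dots,n\}$ with $|s|=j$, let $\hat R_s$ be the corresponding integral over the rays $w=x_k+it$, $t>0$, $k\in s$. We use the measure $dt$, the value $Y=2\sum w-\sum x$, and the branch of the product of sines whose argument tends to $0$ as all $t\to0$. The function $\hat R_s$ is holomorphic for $\operatorname{Re}p>0$.

Deform each arch into two rays. This gives $R=I(\theta)^{T}\hat R$, where $I(\theta)_{sa}$ vanishes unless $s$ contains exactly one end of each arch of $a$. In that case it is a product over the arches. An arch with its left end in $s$ contributes $e^{i\pi/6}$, or $e^{i\pi/6-i\theta}$ if it crosses the seam. An arch with its right end in $s$ contributes the inverse. Up to a change of gauge, $I$ is the intertwiner of [2].

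Summing over the orientations of loops gives $\mathcal G(2\cos\theta)=I(\theta)^TI(-\theta)$. Hence $\hat R=I(-\theta)\Phi$.

Apply the row vector with entries $\prod_{k\in s}\omega^{-k}$. Its pairing with a column of $I(-\theta)$ factorizes over the arches. An arch $(k,k+1)$ away from the seam gives $\omega^{-k}(e^{i\pi/6}+e^{-i\pi/6}\omega^{-1})=0$. Only $\sigma_j$ has no such arch. Up to a constant phase, we obtain
$$R_*:=\sum_s\Big(\prod_{k\in s}\omega^{-k}\Big)\hat R_s=\Phi_{\sigma_j}(p)\prod_{k=1}^j2\sin\frac{\pi(p-2k)}3.\tag{4.1}$$
The product has a zero of order $\lceil j/3\rceil$ at $p_0$. It remains to compute $R_*(p_0)$.

Let $\Gamma$ be the polygonal path from $i\infty$ through $-i$ and $2\pi-i$ to $2\pi+i\infty$. Consider
$$\int_{w_1<\dots<w_j\text{ on }\Gamma}\ \prod_{k<l}\Big(2\sin\frac{w_l-w_k}2\Big)^{4/3}\prod_kg(w_k)\,dw_k,\qquad g(w)=e^{ipw/3}\prod_{k=1}^n\Big(2\sin\frac{x_k-w}2\Big)^{-2/3}.\tag{4.2}$$
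The first product uses principal branches, and $g$ is holomorphic off the rays.

Shrink $\Gamma$ onto hairpins around the rays. Suppose that one ray carries two or more variables, and move the second lowest from its left side to its right side. This multiplies $g$ by $e^{-4\pi i/3}$ and the factor shared with the lowest variable by $e^{4\pi i/3}$. It also reverses the orientation. These contributions therefore cancel.

A ray $k$ carrying one variable contributes $\omega^{-k}$ times a non-zero constant. So $R_*$ is a non-zero multiple of (4.2) times $e^{-ip\sum x_k/6}\prod_{k<l}(\sin\frac{x_l-x_k}2)^{1/3}$.

At $p=p_0$ the function $g$ is $2\pi$-periodic. The contributions with variables on the vertical sides of $\Gamma$ then cancel in pairs, by moving the highest such variable to the opposite side. With $u_k=e^{-iw_k}$, what remains is a non-zero multiple of
$$\oint\prod_{k<l}|u_k-u_l|^{4/3}\prod_{k,l}(1-u_ke^{ix_l})^{-2/3}\prod_k\frac{du_k}{u_k^{r+1}},\qquad |u_k|=e^{-1}.$$
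By the Cauchy identity and orthogonality of Jack polynomials with parameter $3/2$ [20], this is a non-zero multiple of the Jack polynomial of shape $(r^j)$ in the $e^{ix_l}$. For $r\in\{0,1\}$ that polynomial is $E_j^{\,r}$. $\square$

## 5 Jordan blocks in the continuum limit

*In this section $\theta=\pi(1+\delta)/3$ and $\mathcal O=\mathbb C[[\delta]]$. The letters $k,l,p,\bar p$ denote elements of $\mathcal P$.*

### 5.1 The algebra $\mathcal A$

The leading coefficient of the term of (3.2) with momentum $p+\delta$ is the primary field
$$\Psi_p=(-1)^{(p-1)\nu_\sigma}C(p+\delta)\,\Phi(p+\delta).$$
The function $C$ has a simple zero at even $p\in\mathcal P$, and is finite and non-zero at odd $p\in\mathcal P$. Apply proposition 4.1 with $p_0=|p|$, or take $n=0$ if $p=1$. We find that
$$\text{for some datum, }\ \delta^{d(p)}\Psi_p\ \text{ has a finite non-zero limit as }\delta\to0.\tag{5.1}$$

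Let $V_p$ be the Verma module over $\mathcal O$ with weight $h_{p+\delta}$ and highest weight vector $v_p$. On $\bigoplus_pV_p$, let $\Pi_\Delta$ project each $V_p$ onto its level $\Delta-h_p$. Let $\mathcal A$ be the $\mathcal O$-span of the operators $u\Pi_\Delta u'$, with $u,u'$ in the enveloping algebra.

Then $\mathcal A$ is an algebra, stable under the Shapovalov adjoint $*$. It is the direct sum of three algebras, one for each family. Each $\Pi_\Delta\mathcal A\Pi_{\bar\Delta}$ is a free $\mathcal O$-module of finite rank.

Over $\mathbb C((\delta))$ each $V_p$ is irreducible. From now on, $\pi$ denotes the module map on $\bigoplus_p\operatorname{End}V_p$ that sends the projector on $v_p$ to $\Psi_p$. At each datum its values are Laurent series in $\delta$.

**Lemma 5.1.** *The fields in $\pi(\mathcal A)$ have no pole at $\delta=0$. Let $\pi_0$ be the value of $\pi$ there. The expansion of theorem 2.1 holds, with*
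$$W_\Delta(\log\varepsilon)=\varepsilon^{2(L_0-\Delta)}\pi_0(\Pi_\Delta),\qquad \mathcal H=\pi_0(\mathcal A).$$

*Proof.* By lemmas 3.2 and 3.3,
$$Z_\sigma=\sum_\Delta\varepsilon^{2\Delta}\,\pi\big(\varepsilon^{2(L_0-\Delta)}\Pi_\Delta\big).$$
For $\delta$ on a small circle, Cauchy's estimates in $\varepsilon^2$ bound $F^{(m)}(p+\delta)$ by $K^{p^2+m}$. So the series converges normally for small $\varepsilon$, and we may take Laurent coefficients in $\delta$ term by term.

Each Laurent coefficient is a series in the $\varepsilon^{2\Delta}$ with polynomial coefficients in $\log\varepsilon$. The same bound shows that this series is asymptotic as $\varepsilon\to0$, so its sum determines its terms. Since $Z_\sigma$ is regular at $\delta=0$, every term is regular, and the value at $\delta=0$ is the stated expansion.

In particular $\pi(\Pi_\Delta)$ is regular. The operators $L_m,\bar L_m$ preserve regularity, and the $\Pi_\Delta$ generate $\mathcal A$. $\square$

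On $\mathcal A/\delta\mathcal A$, multiplication by $\Pi_\Delta$ projects on a generalized eigenspace of $L_0$ or $\bar L_0$. Submodules are therefore the same as two-sided ideals. Thus $\mathcal H$ is a quotient algebra of $\mathcal A/\delta\mathcal A$. The dimension count of paragraph 5.3 will show that the two are equal.

### 5.2 Two central elements

Let $N$ act on $V_p$ as $p\delta/12$. Then $N\Pi_\Delta=(L_0-\Delta-\delta^2/24)\Pi_\Delta$ lies in $\mathcal A$. The operator $N$ is central, and on $\mathcal H$ it is the nilpotent part of both $L_0$ and $\bar L_0$.

Let $S$ act on $V_p$ as $\chi(p)\delta$, where $\chi(p)=\sin(\pi p/2)$. It vanishes on the two even families.

**Lemma 5.2.** *$S\Pi_\Delta\in\mathcal A$ for every $\Delta$.*

*Proof.* Let the central charge vary. Write $c=13-6(g+g^{-1})$ with $g$ near $3/2$, and $h=(y^2-(g-1)^2)/4g$. The Kac weight $h_{r,s}$ corresponds to $y=rg-s$, and $h_{r,s}+rs$ to $y=rg+s$. The function $f=\cos\pi y$ is holomorphic in $(h,g)$ and takes the same value at these two weights.

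We construct operators
$$Q_m=\sum_{|\lambda|=|\mu|\le m}L_{-\lambda}\,f_{\lambda\mu}(L_0,g)\,L_\mu,$$
indexed by partitions and with holomorphic coefficients, that act as $f$ on the levels $\le m$ of every Verma module. Take $Q_0=f(L_0,g)$.

Given $Q_{m-1}$, let $T$ be the matrix of $f-Q_{m-1}$ on level $m$, and let $G$ be the Shapovalov matrix there. The new coefficients must form the matrix $TG^{-1}$. Its only possible poles are on the curves $h=h_{r,s}$.

At a generic point of such a curve, $\ker G$ is level $m-rs$ of the submodule $V(h+rs)$. By the Kac determinant formula [19], its dimension is the order of vanishing of $\det G$. So $G^{-1}$ has a simple pole, whose residue has its image in $\ker G$. By induction $T$ vanishes on $\ker G$. Hence $TG^{-1}$ is holomorphic.

Now set $g=3/2$. Expanding the coefficients in Taylor series shows that $Q_m\Pi_\Delta\in\mathcal A$. For large $m$ and odd $p$, it acts on $\Pi_\Delta V_p$ as $\cos\frac{\pi(p+\delta)}2=-\chi(p)\sin\frac{\pi\delta}2$. This is $S$ up to a unit of $\mathcal O$. $\square$

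Let $\mathcal Z_p$ be the $\mathcal O$-algebra of functions on $\{k:k\preceq p\}$ generated by $N$ and $S$, and let $\bar{\mathcal Z}_p=\mathcal Z_p/\delta\mathcal Z_p$. Write $\mathbf 1_k$ for the indicator function of $k$.

**Lemma 5.3.** *Let $d=d(p)$. If $p$ is even or $d=0$, then $\bar{\mathcal Z}_p=\mathbb C[N]/(N^{d+1})$. Otherwise*
$$\bar{\mathcal Z}_p=\mathbb C[N,S]\big/\big(S^2,\ N^d\pm\tfrac d4SN^{d-1}\big),\tag{5.2}$$
*with opposite signs for the two labels of depth $d$, and $N$ has cells of ranks $d+1$ and $d-1$.*

*In all cases $N^d$ spans the socle. For every $k\preceq p$, the function $\delta^d\mathbf 1_k$ lies in $\mathcal Z_p$, and its class is a non-zero multiple of $N^d$.*

*Proof.* Filter the complex functions on $\{k\preceq p\}$ by giving degree one to $k$ and $\chi(k)$. Then $\bar{\mathcal Z}_p$ is the associated graded algebra. The first case is polynomial interpolation on $d+1$ points.

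In the second case the set consists of $2d$ consecutive elements of $1+6\mathbb Z$, on which $\chi$ alternates. Let $f_\pm$ be the monic polynomial of degree $d$ that vanishes where $\chi=\pm1$. Then
$$\chi^2=1,\qquad (f_++f_-)+\chi\,(f_+-f_-)=0.$$
The sums of the roots of $f_+$ and $f_-$ differ by $\pm6d$, with opposite signs for $p=1+6d$ and $p=1-6d$. The leading terms of these two identities are the relations in (5.2). Both sides of (5.2) have dimension $2d$, so they are equal.

This complete intersection has a one-dimensional socle, in degree $d$, spanned by $N^d$. The cokernel of $N$ has dimension at most two, which gives the ranks.

It remains to see that $\mathbf 1_k$ does not have degree less than $d$. Such a function is $f+\chi g$ with $\deg f<d$ and $\deg g<d-1$. If it vanishes on one class of $\chi$, then $f=\pm g$. On the other class it is then a polynomial of degree less than $d-1$, and cannot vanish at exactly $d-1$ points. $\square$

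### 5.3 The construction of the Jordan cells

By the density theorem, $\mathcal A$ maps onto $\bigoplus_p\operatorname{End}L(h_p)$. On any finite set of weights the kernel is topologically nilpotent, because it kills all composition factors of the $V_k/\delta V_k$. Idempotents therefore lift.

Choose a self-adjoint idempotent $e_p\in\Pi_{h_p}\mathcal A\Pi_{h_p}$ lifting the projector on the highest weight vector of $L(h_p)$. Each $\Pi_\Delta$ is a sum of orthogonal primitive idempotents, of which $\dim L(h_p)_\Delta$ are equivalent to $e_p$. As modules over $\mathbb C[N]$,
$$\Pi_\Delta\mathcal H\,\Pi_{\bar\Delta}\simeq\bigoplus_{p,\bar p}L(h_p)_\Delta\otimes L(h_{\bar p})_{\bar\Delta}\otimes e_p\mathcal He_{\bar p},\tag{5.3}$$
with $N$ acting on the last factor.

The $\mathcal O$-module $e_pV_k$ has rank one if $k\preceq p$, and is zero otherwise. Hence
$$\dim e_p\mathcal He_{\bar p}\le\#\{k:\ k\preceq p,\ k\preceq\bar p\}.\tag{5.4}$$
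For $k\preceq p$, let $u_{pk}$ generate $e_pV_k$. Choose $a_{pk}\in e_p\mathcal Ae_k$ with $a_{pk}v_k=u_{pk}$.

**Lemma 5.4.** *The Shapovalov norm $\langle u_{pk},u_{pk}\rangle$ has order $d(p)-d(k)$ in $\delta$.*

*Proof.* This order is the multiplicity of $L(h_p)$ in the cokernel of the Shapovalov map of $V_k$. By the Kac determinant formula, the cokernel has character $\sum\operatorname{ch}V(h_{3r+2s})$, summed over $r,s\ge1$ with $3r-2s=\pm k$.

For even $k$, each label $l\succ k$ occurs once in this sum. For odd $k$, the labels that occur are those $l\succ k$ with $d(l)-d(k)$ odd, each once. In both cases exactly $d(p)-d(k)$ of them satisfy $l\preceq p$. $\square$

**Lemma 5.5.** *Let $k\preceq p,\bar p$, and let $b_k$ be the image of $a_{pk}a_{\bar pk}^*$ in $e_p\mathcal He_{\bar p}$. Then $\mathbb C[N,S]\,b_k\simeq\bar{\mathcal Z}_k$. For every $l\succeq p,\bar p$, the ideal generated by $N^{d(k)}b_k$ contains $N^{d(l)}e_l$, which is non-zero.*

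*Proof.* By lemma 5.3, $N^{d(l)}e_l$ is a non-zero multiple of $\pi_0(\delta^{d(l)}\mathbf 1_le_l)=\lim\delta^{d(l)}\Psi_l$. This is non-zero by (5.1).

Likewise, $N^{d(k)}b_k$ is a non-zero multiple of the image of the operator $\delta^{d(k)}u_{pk}\langle u_{\bar pk},\cdot\,\rangle$, which is supported on $V_k$.

Modulo $\delta$, the vector $u_{pk}$ is the singular vector generating $V(h_p)\subset V(h_k)$, and this submodule contains $V(h_l)$. So some element of $e_l\mathcal Ae_p$ sends $u_{pk}$ to $u_{lk}$. The same holds for $\bar p$. The ideal therefore contains the image of
$$\delta^{d(k)}u_{lk}\langle u_{lk},\cdot\,\rangle=\delta^{d(k)}\langle u_{lk},u_{lk}\rangle\,\mathbf 1_ke_l.$$
By lemma 5.4 this is a unit times $\delta^{d(l)}\mathbf 1_ke_l$. By lemma 5.3 its image is a non-zero multiple of $N^{d(l)}e_l$.

In particular $N^{d(k)}b_k\ne0$. The module $\mathbb C[N,S]b_k$ is a quotient of $\bar{\mathcal Z}_k$ in which the socle survives, so it is all of $\bar{\mathcal Z}_k$. $\square$

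*Proof of theorem 2.1.* We begin with (ii). By (5.3), it suffices to describe $N$ on $e_p\mathcal He_{\bar p}$.

If $p$ and $\bar p$ are comparable, let $k$ be the smaller. By lemma 5.5 the bound (5.4) is attained, and $e_p\mathcal He_{\bar p}\simeq\bar{\mathcal Z}_k$. Lemma 5.3 gives the first two rows of the table.

Now let $p\ne\bar p$ be odd labels of the same depth $d$. If $d=1$, the space is spanned by $b_1\neq0$. If $d\ge2$, the bound (5.4) is $2d-1$. Let $k,k'$ be the two labels of depth $d-1$. The elements $b_k$ and $b_{k'}$ generate submodules of dimension $2d-2$. Their annihilators differ, because of the signs in (5.2). The space is therefore their sum and has dimension $2d-1$. On it $N^d=0$ and $N^{d-1}\ne0$.

For $d=2$ this forces the ranks $2$ and $1$. For $d\ge3$, suppose that $\ker N$ contains a vector outside $\mathbb C[N,S]b_k$. After rescaling it is $b_{k'}-zb_k$ with $z\in\mathbb C[N,S]$. The second relation of $\bar{\mathcal Z}_k$ is divisible by $N$, so it would also annihilate $b_{k'}$, a contradiction. Thus $\dim\ker N=2$, and the ranks are $d$ and $d-1$. This proves (ii).

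Equality holds in (5.4), so $\mathcal H$ has the character of $\bigoplus_pV(h_p)\otimes V(h_p)$. Filter $\mathcal H$ by the ideals generated by the $e_k$ with $|k|\le|p|$. By the same dimension count, the elements $b_k\in e_p\mathcal He_p$ with $k\prec p$ generate the maximal ideal of $\bar{\mathcal Z}_p$. So modulo the preceding ideal $Ne_p=0$, and all weights below $h_p$ vanish. Each quotient of the filtration is thus generated by a primary vector of weights $(h_p,h_p)$. By the character, it is all of $V(h_p)\otimes V(h_p)$.

Finally, each non-zero $e_p\mathcal He_{\bar p}$ has a one-dimensional socle over $\mathbb C[N,S]$. In the incomparable case this follows from the argument above, applied to a vector killed by both $N$ and $S$. By lemma 5.5, every non-zero submodule within one family contains $N^{d(l)}e_l$ for all sufficiently deep $l$. Any two such submodules meet, so each of the three summands is indecomposable. $\square$

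*Proof of corollary 2.2.* By lemma 5.1, the largest degree of $W_\Delta$ is the largest $m$ with $N^m\Pi_\Delta\ne0$ in $\mathcal H$. This is the largest $d(p)$ with $L(h_p)_\Delta\ne0$. For $p\ne1$ we have $h_p>0$, so $L(h_p)$ is non-zero at every level. This gives the first statement.

If $|p|=2j$ and $\Delta=h_p$, the leading coefficient is a non-zero multiple of $N^{d(p)}e_p$, and hence of $\lim\delta^{d(p)}\Psi_p$. Proposition 4.1 with $r=0$ evaluates it. $\square$

## 6 Concluding remarks

For percolation, $L_0$ has Jordan cells of every rank in the sector without defects, and the largest rank at weight $(\Delta,\Delta)$ grows like $\sqrt{2\Delta/3}$. Morin-Duchesne and Saint-Aubin asked whether the singular part of the inverse intertwiner is physically relevant. Equation (4.1) shows that it is: its poles become poles of the primary fields, and their orders fix the powers of $\log\varepsilon$ in percolation probabilities.

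The theorem concerns limits of amplitudes, and does not assert the convergence of lattice operators. It does not cover representations that tie different numbers of defects together. These include the representation $\rho$ of [2] and the tilting modules for which the precise ranks are conjectured in [5].

The only inputs specific to the triangular lattice are Cardy's formula and convergence to $\mathrm{SLE}_6$. The transfer matrix of [2] at $\beta=1$ describes bond percolation on the square lattice, for which versions of both have been announced [21]. For other loop weights, the algebra of section 5 should adapt, and the main missing step is an analogue of proposition 3.1.

# Appendices

## A Properties of the screening integrals

A *gap* is the distance between two consecutive marked points. A *simple collision* is a limit in which one gap closes while $\tau$ and the other gaps have positive limits. Joining the two colliding points turns $a$ into a link state $a'$ on $n-2$ points, and creates $\iota\in\{0,1\}$ non-contractible loops. Put $\zeta=\vartheta'/\vartheta$.

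**Lemma A.1.** *Fix $n$, a real $\theta$ and $\tau_0>0$, and let $\tau\le\tau_0$.*

*(a) For each $i$, $\ \big(-\partial_\tau+3\partial_{x_i}^2+\sum_{k\ne i}2\zeta(x_k-x_i)\partial_{x_k}\big)J_a=0$.*

*(b) $J_a$ is bounded.*

*(c) At a simple collision, $J_a\to\alpha^\iota J_{a'}$.*

*(d) If $n\ge2$ and all ratios $\text{gap}/\tau$ tend to infinity, then $J_a\to\alpha^{\nu_a}$.*

*(e) If $a$ is a single arch of length $u\le\tau$, then $J_a=J_\varnothing+O(u/\tau)$, with $\nu_\varnothing=\nu_a$.*

*Proof.* (a) Lift the integration paths to disjoint arches in the cylinder, and replace each by a Pochhammer loop. We may then differentiate under the integral and discard total derivatives.

Let $z_1=x_i$ and $\zeta_{kl}=\zeta(z_k-z_l)$. It suffices to show that the integrand, including $1/\eta$, is killed by
$$-\partial_\tau+3\partial_1^2+\sum_{k>1}\Big(2\zeta_{k1}\partial_k+\tfrac13c_k(c_k-1)\zeta'_{k1}\Big),$$
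since the terms belonging to screenings are total derivatives.

Put $\varphi=\zeta'+\zeta^2$ and $\gamma=\partial_\tau\log\eta$, and let $T_{kl}=\zeta_{1k}\zeta_{kl}+\zeta_{kl}\zeta_{l1}+\zeta_{l1}\zeta_{1k}$. The heat equation for theta functions and the addition formula for the Weierstrass zeta function read
$$\partial_\tau\log\vartheta=\varphi-3\gamma,\qquad \varphi_{1k}+\varphi_{kl}+\varphi_{1l}+2T_{kl}=3\gamma.$$
The terms with $U'$ cancel, and $\partial_\tau U=3U''$. The remaining terms, multiplied by $3$ and divided by the integrand, are
$$3\gamma\Big(1+\sum_{k<l}c_kc_l\Big)+\sum_{k>1}c_k(c_k+1)\varphi_{1k}-\sum_{1<k<l}c_kc_l(\varphi_{kl}+2T_{kl}).$$
This vanishes by the addition formula and $\sum_{k>1}c_k=-1$.

(b) Use the coordinate $s=\pi z/\tau$, on a circle of length $2\pi^2/\tau$. Put $\tilde q=e^{-2\pi^2/\tau}$ and $H=m+\Sigma$. The modular transformations are
$$\eta=\sqrt{\frac\pi\tau}\,\tilde q^{1/24}(\tilde q)_\infty,\qquad\vartheta(z)=\frac\tau\pi e^{z(2\pi-z)/4\tau}\,\Theta(s),\qquad \Theta(s)=\prod_{k\ge1}\frac{(1-\tilde q^{k-1}e^{-s})(1-\tilde q^ke^s)}{(1-\tilde q^k)^2}.$$
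Write $z_{kl}=|z_k-z_l|$, and let $\bar H$ be the mean of $H$. Charge neutrality gives $\sum_{k<l}c_kc_lz_{kl}(2\pi-z_{kl})=-2\pi\int(H-\bar H)^2dz$. Therefore
$$J_a=\frac{b_0^{-j}}{(\tilde q)_\infty}\sum_{m\in\nu_a+2\mathbb Z}D_m\int e^{-\frac16\int H(H-1)\,ds}\prod_{k<l}\Theta(|s_k-s_l|)^{c_kc_l/3}\prod_A\omega^{\phi_A}ds_A.\tag{A.1}$$

Let $\rho$ be the distance on this circle, truncated at $1$. It is a metric, and $\Theta$ is comparable to it. For two sets of $j$ points, let $\mathcal C(X,X')$ be the product of the $\rho$-distances within each set, divided by the product of those between the sets. Let $X$ and $X'$ be the odd and even marked points, and $W$ the screenings. The product of the $\Theta$'s in (A.1) is comparable to
$$\mathcal C(X,W)^{2/3}\,\mathcal C(X',W)^{2/3}\,\mathcal C(X,X')^{-1/3}.$$

We use a matching argument like that of [22]. Removing the closest pair $(x,w)\in X\times W$ and using the triangle inequality gives $\mathcal C(X,W)\le K\rho(x,w)^{-1}\mathcal C(X\setminus x,W\setminus w)$. By induction, $\mathcal C(X,W)\le K\prod\rho^{-1}$ for some matching of $X$ with $W$. The same holds for $X'$.

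The sets $X$ and $X'$ interlace, so a closest pair of marked points is of the form $(x,x')\in X\times X'$. Removing it changes $\mathcal C(X,X')$ by a factor comparable to $\rho(x,x')$. Moreover $\rho(x,x')\rho(y,y')\le3\rho(x,y')\rho(y,x')$ for other points $y\in X$, $y'\in X'$. By induction, $\mathcal C(X,X')\ge K^{-1}\prod\rho^{-1}$ for *every* matching of $X$ with $X'$.

The product of the $\Theta$'s is thus bounded by a finite sum of products of the kernels
$$\rho(x,x')^{1/3}\,\rho(w,x)^{-2/3}\,\rho(w,x')^{-2/3},\tag{A.2}$$
with one kernel for each screening and each marked point used once.

Between marked points, $H$ only decreases, by steps of $2$. So on one side of each screening, $H\notin\{0,1\}$ all the way to the next marked point. The sum over $m$ of $|D_m|$ times the exponential is therefore at most $Ke^{-r/6}$, where $r$ is the largest distance from a screening to the set of marked points. With this decay, the kernels (A.2) have uniformly bounded integrals.

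(c) The kernel (A.2) of the colliding pair concentrates at the scale of the gap, and the other kernels are uniformly integrable. If no screening is near the collision, the integrand tends to zero. So the limit comes from exactly one screening at the scale of the gap.

This screening lies to the left of, between, or to the right of the two points. Each position gives the local integral $b_0$. The three charges sum to zero and decouple from the others. If the screening belongs to an arch passing over both points, the three phases are proportional to $1,\omega,\omega^2$ and cancel. Otherwise there are four cases.

1. *The points are joined by the short arch.* Its screening gives the factor $1$.
2. *They end two arches lying side by side.* Either screening may collide. The other runs over its own arch, and the two terms add up to the integral over the merged arch.
3. *They end two nested arches.* The outer screening may collide in two positions, and the inner one in one. When the surviving screening is under the inner arch, the phases $1,\omega,\omega^{-1}$ cancel. What remains is the integral between the two far ends.
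4. *They are joined by an arch around the cylinder.* Its screening collides at either end, which shifts $Y$ by $\pm2\pi$. The identity $D_{m+1}+D_{m-1}=\alpha D_m$ gives $\alpha J_{a'}$.

(d) By the bound in (b), only screenings at bounded distance from marked points contribute to the limit. Away from these points $H$ must lie in $\{0,1\}$. At the origin this forces $m=\nu_a$.

Each point where $H$ drops from $1$ to $0$ then has exactly one screening nearby, and each arch has exactly one such end. By induction from the innermost arches, every screening sits at that end of its own arch. The phase is $1$, and each local integral is $\int_0^\infty e^{-s/3}(1-e^{-s})^{-2/3}ds=b_0$. The limit is $D_{\nu_a}=\alpha^{\nu_a}$.

(e) This follows from (A.1) and $\Theta(s)=s(1+O(s))$. $\square$

## B Proof of proposition 3.1

### B.1 A maximum principle

We use two published results.

- For simply connected lattice domains converging in the sense of Carathéodory, crossing probabilities converge to Cardy's formula, and the driving function of the exploration path converges to that of $\mathrm{SLE}_6$ [23].
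- Until it reaches the hole or disconnects another marked point from it, $\mathrm{SLE}_6$ is annulus $\mathrm{SLE}_6$ up to a time change ([24, theorem 1.1], see also [13]).

When the interface from $x_i$ is explored, the conformal parameters therefore converge to the diffusion
$$d\tau=-dt,\qquad dx_i=\sqrt6\,dB_t,\qquad dx_k=2\zeta(x_k-x_i)\,dt.\tag{B.1}$$

Fix $\alpha\in(-1,1)$, $\tau_0$ and $n\ge2$. Let $G_a$ be the lattice expectation of $\alpha^l$, where $l$ is the number of non-contractible loops once the interfaces are closed outside by $a$. For $\xi=(\tau,x,a)$, let $\mathcal E(\xi)$ be the supremum of $\limsup|G_a-J_a|$ over both colourings and all admissible sequences with these parameters.

By lemma A.1(b), $M=\sup_{\tau\le\tau_0}\mathcal E$ is finite. Since $\mathcal G(\alpha)$ is invertible, it suffices to prove that $M=0$.

If the diffusion from $\xi$ enters an open set $O$ with probability $\varpi$, then
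$$\mathcal E(\xi)\le\varpi\sup_O\mathcal E+(1-\varpi)M.\tag{B.2}$$
To see this, stop on entering a compact subset of $O$ or on leaving a large compact set of parameters. The lattice quantity $G_a$ is a martingale by the domain Markov property, and $J_a$ is one by lemma A.1(a). In a Skorokhod coupling, the slit annuli almost surely form an admissible sequence. Fatou's lemma and exhaustion by compact sets give (B.2).

Three further observations are needed.

1. *Collisions.* Near a simple collision, Cardy's formula shows that the short arc is shielded, with probability close to one, by a path of the other colour. Recolouring this arc shows that $G_a$ also satisfies lemma A.1(c).

2. *Thin annuli.* If all gaps exceed $\Lambda\tau$ with $\Lambda$ large, all white arcs are connected to the hole with probability close to one. There are then $\nu_a$ non-contractible loops. By lemma A.1(d), $\mathcal E\le\epsilon(\Lambda)$ in this region, where $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$.

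3. *Reaching a collision.* Let $g$ be a gap, and let $3r$ be the minimum of $\tau$ and the adjacent gaps. Explore from one end of the gap. The interface may pass the other end before leaving the rectangle of height $r$ that extends by $r$ beyond both ends. This produces a simple collision. By locality and scale invariance, its probability is bounded below when $g/r$ is bounded above.

### B.2 The cases $n=0$ and $n=2$

Let $n=2$, and let $u$ be the length of the arch $a$. Let $\mathcal E_0(\tau)$ be the error defined in the same way for $n=0$.

The number of non-contractible loops is the least number of colour changes along a path from the outside to the hole. If a path of one colour shields the covered arc, recolouring that arc does not change this number. If there is no such path, both colours cross a half-annulus around the arc, with radii of orders $u$ and $\tau$. By Harris's inequality and Cardy's formula, this has limiting probability $O((u/\tau)^{2/3})$. With lemma A.1(e), we get
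$$|\mathcal E(\tau,u)-\mathcal E_0(\tau)|\le K(u/\tau)^{2/3}\quad\text{for small }u/\tau.\tag{B.3}$$
In particular $\mathcal E_0\le M$.

Suppose $M>0$, and choose $\Lambda\ge1$ with $\epsilon(\Lambda)<M$. Let $O=\{u>\min(\frac12,\Lambda\tau)\}$. At a point of $O$, either both gaps exceed $\Lambda\tau$, or $2\pi-u\le4\pi\Lambda\tau$. In the second case observation 3 applies to the gap $2\pi-u$. That collision creates a non-contractible loop, so the error there is at most $|\alpha|M$. By (B.2), $\sup_O\mathcal E\le M-\kappa$ for some $\kappa>0$.

For $u\le1$ we have $2\zeta(u)\ge\cot(u/2)\ge3/(2u)$. Hence $(u/\tau)^{1/2}$ is a submartingale for (B.1) until $u$ reaches $0$ or $\min(1,2\Lambda\tau)$. This happens before $\tau=0$, because each halving of $\tau$ gives a chance of exit that is bounded below.

Let $v>0$ be small. Starting from $u/\tau\ge v$, the diffusion enters $O$ with probability at least $(v/2\Lambda)^{1/2}$. Use (B.2) for $u/\tau\ge v$, and (B.3) for smaller $u$. This gives
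$$M\le M-\kappa\,(v/2\Lambda)^{1/2}+2Kv^{2/3},$$
which is false for small $v$. So $M=0$, and also $\mathcal E_0=0$.

### B.3 The induction

Let $n\ge4$. By induction and observation 1, $\mathcal E$ tends to zero at every simple collision.

If the smallest gap is at most $\Lambda\tau$, observation 3 and (B.2) give $\mathcal E\le(1-\varpi)M$ for some $\varpi=\varpi(\Lambda)>0$. Otherwise $\mathcal E\le\epsilon(\Lambda)$. Thus $M\le\epsilon(\Lambda)$ for every $\Lambda$, and $M=0$. $\square$

## References

[1] V. Gurarie, Nucl. Phys. B 410 (1993) 535.

[2] A. Morin-Duchesne, Y. Saint-Aubin, *Jordan cells of periodic loop models*, arXiv:1302.5483.

[3] V. Gorbenko, B. Zan, JHEP 10 (2020) 099; R. Nivesvivat, S. Ribault, SciPost Phys. 10 (2021) 021; L. Liu, J. L. Jacobsen, H. Saleur, arXiv:2403.19830.

[4] R. Vasseur, J. L. Jacobsen, H. Saleur, *Logarithmic observables in critical percolation*, arXiv:1206.2312.

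[5] A. M. Gainutdinov, N. Read, H. Saleur, R. Vasseur, arXiv:1409.0167, section 7.2.

[6] F. Camia, Y. Feng, arXiv:2407.04246 and arXiv:2508.16047.

[7] X. Sun, S. Xu, Z. Zhuang, *Annulus crossing formulae for critical planar percolation*, arXiv:2410.04767.

[8] J. Cardy, *The O(n) model on the annulus*, J. Stat. Phys. 125 (2006) 1.

[9] V. Pasquier, H. Saleur, Nucl. Phys. B 330 (1990) 523.

[10] V. Dotsenko, V. Fateev, Nucl. Phys. B 240 (1984) 312; G. Felder, Nucl. Phys. B 317 (1989) 215.

[11] J. Dubédat, J. Stat. Phys. 123 (2006) 1183; S. Flores, P. Kleban, arXiv:1303.7182; Y. Feng, M. Liu, E. Peltola, H. Wu, arXiv:2406.06522.

[12] S.-S. Byun, N.-G. Kang, H.-J. Tak, arXiv:1806.03638; J. Zhang, arXiv:2505.14762.

[13] J. Dubédat, *Critical percolation in annuli and SLE$_6$*, arXiv:math/0306056.

[14] G. Lawler, O. Schramm, W. Werner, Electron. J. Probab. 7 (2002), no. 2.

[15] B. Feigin, D. Fuchs, *Casimir operators in modules over the Virasoro algebra*, Soviet Math. Dokl. 27 (1983); V. Kac, Proc. Natl. Acad. Sci. USA 81 (1984) 645.

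[16] W. Soergel, J. Amer. Math. Soc. 3 (1990) 421.

[17] M. Gaberdiel, I. Runkel, J. Phys. A 41 (2008) 075402.

[18] P. Martin, H. Saleur, Commun. Math. Phys. 158 (1993) 155; J. Graham, G. Lehrer, Enseign. Math. 44 (1998) 173.

[19] B. Feigin, D. Fuchs, *Verma modules over the Virasoro algebra*, Lecture Notes in Math. 1060 (1984); K. Iohara, Y. Koga, *Representation Theory of the Virasoro Algebra*, Springer (2011).

[20] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., section VI.10.

[21] OpenAI, *Conformal limits of critical square-lattice random-cluster interfaces*, preprint (2026), github.com/openai/math.

[22] J. Junnila, E. Saksman, C. Webb, Ann. Appl. Probab. 30 (2020) 2099.

[23] S. Smirnov, C. R. Acad. Sci. Paris 333 (2001) 239; F. Camia, C. Newman, Probab. Theory Relat. Fields 139 (2007) 473; A. Kemppainen, S. Smirnov, Ann. Probab. 45 (2017) 698.

[24] D. Zhan, *Stochastic Loewner evolution in doubly connected domains*, arXiv:math/0310350.
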